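# The Strauss exponent is critical for $i\partial_tu+\Delta u=|u|^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small localized solutions of $i\partial_tu+\Delta u=|u|^p$ on $\mathbb R^d$ are known to be global when $p$ exceeds the Strauss exponent $p_S(d)$. Blow-up for such data was known only for $p\le 1+2/d$. We close this gap: in every dimension, small-data global existence in Strauss's class fails for all $1<p\le p_S(d)$. We find the exact order of the lifespan for $1+2/d\le p<p_S(d)$, and for $p=p_S(d)$ when $d\le9$. For $p=2$ and $d=2,3$, every nonzero solution with data in $L^1\cap L^2$ blows up.

## 1. Introduction

Consider
$$
i\partial_tu+\Delta u=|u|^p,\qquad u(0)=u_0\in L^2(\mathbb R^d),\qquad 1<p<1+\tfrac4d. \tag{1}
$$
The nonlinearity $\lambda|u|^p$, $\lambda\in\mathbb C\setminus\{0\}$, reduces to this one on multiplying $u$ by a constant. Let $T^*(u_0)$ be the forward lifespan. The Strauss exponent is
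$$
p_S=p_S(d)=\frac{d+2+\sqrt{d^2+12d+4}}{2d}\in\Big(1+\frac2d,\ 1+\frac4d\Big).
$$

### Previous results

- For $p>p_S$, data small in $H^1\cap L^{(p+1)/p}$ give global solutions (Strauss [St]).
- For $p\le1+2/d$, Ikeda and Wakasugi [IW] proved blow-up for integrable data under a sign condition on $\int u_0$. The range between $1+2/d$ and $p_S$ is stated as open in [IW, I].
- At $p=1+2/d$, the best upper bound for integrable data of size $\varepsilon$ was $T^*\le\exp(C\varepsilon^{-2/d})$, again under a sign condition [IS, MS1].
- For larger $p$, small-data blow-up was known for data with a signed tail $|x|^{-k}$, $k<2/(p-1)$ (Ikeda and Inui [II]; see also [FO]). Such data are not integrable.
- For $p<p_S$, Miyazaki and Sobajima [MS2] proved that a global solution with data in a weighted $L^2$ space cannot scatter, in a suitable strong sense, to a nonzero free wave. See [GMT] for inhomogeneous equations. This leaves open whether the solutions are global.
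- For $d=3$ and $p=p_S=2$, almost global existence was proved by Ginibre and Hayashi [GH] and by Wang [W].

### New results

Throughout, we write
$$
a=\frac2{p-1},\qquad b=d-a,\qquad \gamma=a-\frac d2=\frac d2-b>0,
$$
$$
\theta=a+1-\frac{dp}2=p\gamma-1=\frac{2+(d+2)p-dp^2}{2(p-1)} .
$$
Thus $\theta>0$ exactly when $p<p_S$, and $\theta=0$ at $p=p_S$.

**Theorem 1 (blow-up).** Let $0\ne f\in L^1\cap L^2$ and $T_\varepsilon=T^*(\varepsilon f)$. There is $C=C(d,p,f)$ such that the following hold for all sufficiently small $\varepsilon>0$.

1. If $d\ge1$ and $1<p<p_S$, then $T_\varepsilon<\infty$. If $p\ge2/d$, then $T_\varepsilon\le C\varepsilon^{-2p/\theta}$. In the remaining case $d=1$, $p<2$, we have $T_\varepsilon\le C\varepsilon^{-4(p-1)/(4-p)}$.
2. If $d\le9$ and $p=p_S$, then $T_\varepsilon\le\exp(C\varepsilon^{-p(p-1)})$.

No sign condition is imposed on $f$.

**Theorem 2 (sharpness).** Let $d\ge1$ and $f\in\mathcal S(\mathbb R^d)$. There is $c>0$ such that, for small $\varepsilon$,
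$$
T_\varepsilon\ge c\,\varepsilon^{-2p/\theta}\quad\text{if } 1+\tfrac2d\le p<p_S,
\qquad
T_\varepsilon\ge\exp(c\,\varepsilon^{-p(p-1)})\quad\text{if }p=p_S .
$$

In particular, the lifespan at $p=1+2/d$ is polynomial: $T_\varepsilon\asymp\varepsilon^{-4(d+2)/d^2}$.

**Theorem 3 (the critical exponent).** Let $d\ge1$ and $1<p<1+4/d$. All sufficiently small data in $H^1\cap L^{(p+1)/p}$ give global solutions if and only if $p>p_S$. If $p\le p_S$, then for each $k\ge0$ there are data in $C_c^\infty$, arbitrarily small in $H^k\cap L^{(p+1)/p}$, with $T^*<\infty$.

The last result is an analogue of John's theorem [J] for the wave equation.

**Theorem 4.** Let $p=2$ and $d\in\{2,3\}$. Then $T^*(u_0)<\infty$ for every nonzero $u_0\in L^1\cap L^2$.

The "if" part of Theorem 3 is Strauss's theorem, and for $(d,p)=(3,2)$ we claim no novelty for the lower bound in Theorem 2. Two refinements remain open. For $p=p_S$ and $d\ge10$, we construct small blow-up data but do not treat every fixed profile $f$. For $p<1+2/d$, we do not prove that our upper bounds are sharp.

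### Method

The starting point is the mechanism isolated by Wang [W] for $u\bar u$ in three dimensions. Two waves of frequency one create a growing mode of the profile near frequency zero. Wang measures this mode one dyadic frequency at a time, and suppresses it by a low-frequency derivative in the nonlinearity.

We bound the corresponding mode from *below*, for general $p$ and $d$. An outgoing wave of size $\varepsilon$ produces, at length scale $R$, a source of scale-invariant size $\varepsilon^pR^\theta$. The test function method, used as in [IW], bounds that size by a constant. This comparison of exponents appears in [MS2] under the hypothesis of scattering. We show that the test function bound itself forces weak scattering, with a nonzero limit for small data. This proves Theorem 1(1).

When $\theta=0$, the low-frequency mode radiates in turn, and the contributions of different frequencies add up. We capture this with a self-similar free wave taking values in a half-plane. Special positive solutions play a similar role for critical wave equations [YZ, Z].

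## 2. Standard facts

Write $\delta(r)=d(\frac12-\frac1r)$, $q=p+1$, and $DG(t)=\int_0^te^{i(t-s)\Delta}G(s)\,ds$. Call $(n,r)$ admissible if $2\le r<\infty$ and $2/n=\delta(r)<1$. We use the dispersive estimate
$$
\|e^{it\Delta}g\|_r\lesssim|t|^{-\delta(r)}\|g\|_{r'}\qquad(2\le r\le\infty),
$$
and, for admissible pairs, the Strichartz estimates [C]
$$
\|e^{it\Delta}g\|_{L^nL^r}\lesssim\|g\|_2,\qquad \|DG\|_{L^nL^r}\lesssim\|G\|_{L^{\tilde n'}L^{\tilde r'}} .
$$

Let $m=2/\delta(q)$. On a time interval $I$, Hölder's inequality gives
$$
\big\||u|^p-|v|^p\big\|_{L^{m'}L^{q'}}\lesssim|I|^{(p-1)\gamma/2}\big(\|u\|_{L^mL^q}+\|v\|_{L^mL^q}\big)^{p-1}\|u-v\|_{L^mL^q}. \tag{2}
$$
This yields the usual local theory [T, C]. There is a unique maximal solution of $u=e^{it\Delta}u_0-iD|u|^p$ in $C([0,T^*);L^2)\cap L^m_{\rm loc}([0,T^*);L^q)$. It lies locally in every admissible space and solves (1) in distributions. Uniqueness holds in both time directions, and $\|u(t)\|_2\to\infty$ as $t\uparrow T^*$ if $T^*<\infty$. If $\tau^{\gamma/2}\|u_0\|_2$ is small enough, then $T^*>\tau$ and
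$$
\sup_{0\le t\le\tau}\|u(t)-e^{it\Delta}u_0\|_2\lesssim\big(\tau^{\gamma/2}\|u_0\|_2\big)^{p-1}\|u_0\|_2 . \tag{3}
$$
Equation (1) is invariant under $u\mapsto\lambda^au(\lambda^2t,\lambda x)$.

Put $\chi_R(x)=\langle x/R\rangle^{-d-1}$. For $\phi\in\mathcal S$,
$$
|e^{it\Delta}\phi(x)|\le C_\phi\langle t\rangle^{-d/2}\chi_{\langle t\rangle}(x). \tag{4}
$$
This is clear for $0\le t\le1$. For $t\ge1$ it follows from the explicit kernel, since the functions $e^{i|y|^2/4t}\phi(y)$ form a bounded set in $\mathcal S$.

## 3. Blow-up below the Strauss exponent

Let $u_0\in L^1\cap L^2$ and $d\mu=|u|^p\,dx\,dt$. Call $R\ge1$ *allowed* if $2R^2<T^*$. For such $R$, set
$$
M(R)=R^{-b}\int_0^{R^2}\!\!\int\chi_R\,d\mu .
$$

**Lemma 5.** For allowed $R$ and $N\ge0$,
$$
R^{-b}\int_0^{R^2}\!\!\int_{|x|\ge NR}\chi_R\,d\mu\le\frac{C_0}{1+N}\big(1+R^{-b}\|u_0\|_1\big), \tag{5}
$$
where $C_0=C_0(d,p)$. In particular, $M(R)\le C_0(1+R^{-b}\|u_0\|_1)$.

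*Proof.* Take $\zeta\in C_c^\infty((-2,2)\times B(0,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,1]\times B(0,1)$. Fix an integer $l\ge2p'$ and a point $x_0$, and let $\psi=\zeta(t/R^2,(x-x_0)/R)^l$. Then $|\partial_t\psi|+|\Delta\psi|\lesssim R^{-2}\psi^{1/p}$. Testing (1) against $\psi$ and using Hölder's inequality gives
$$
\int\psi\,d\mu\le\|u_0\|_1+CR^{-2+(d+2)/p'}\Big(\int\psi\,d\mu\Big)^{1/p}.
$$
Since $d+2-2p'=b$, Young's inequality yields
$$
\mu\big([0,R^2]\times B(x_0,R)\big)\lesssim R^b+\|u_0\|_1, \tag{6}
$$
uniformly in $x_0$. Summing over a lattice of such balls gives (5). ∎

For $\phi\in\mathcal S$ define $h(t)=\int u(t)\,\overline{e^{it\Delta}\phi}\,dx$. By Duhamel's formula,
$$
h(t)=h(0)-i\int_0^t\!\!\int\overline{e^{is\Delta}\phi}\;d\mu . \tag{7}
$$

**Lemma 6.** If $R$ is allowed and $1\le\tau\le R$, then
$$
|h(R)-h(\tau)|\le C_\phi\big(\tau^{-\gamma}+\tau^{-d/2}\|u_0\|_1\big), \tag{8}
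$$
$$
R^\theta\min_{[R/2,R]}|h|^p\le C_\phi R^{-b}\int_{R/2}^R\!\int\chi_R\,d\mu\le C_\phi M(R). \tag{9}
$$

*Proof.* Let $1\le R'\le R$. By (4), $|e^{it\Delta}\phi|\lesssim R'^{-d/2}\chi_{R'}$ for $t\in[R'/2,R']$. By (7) and Lemma 5, the variation of $h$ on this interval is at most
$$
CR'^{\,b-d/2}M(R')\lesssim R'^{-\gamma}+R'^{-d/2}\|u_0\|_1 .
$$
Summing over $R'=2^{-j}R\ge\tau$ gives (8).

For $t\in[R/2,R]$, Hölder's inequality gives
$$
|h(t)|^p\lesssim R^{-dp/2}R^{d(p-1)}\int|u(t)|^p\chi_R\,dx .
$$
Integrating in $t$ and using $d+1-dp/2=b+\theta$ gives (9). ∎

**Lemma 7 (the outgoing wave persists).** Let $u_0=\varepsilon f$ with $f\in L^1\cap L^2$, and let $\phi\in\mathcal S$ satisfy $\int f\bar\phi=1$. If $\varepsilon$ is small, then $|h(t)|\ge\varepsilon/2$ for all $t\ge0$ with $2t^2<T_\varepsilon$.

*Proof.* Take $\tau=\varepsilon^{-3/(2\gamma)}$, so that $\tau^{\gamma/2}\varepsilon=\varepsilon^{1/4}$. For $t\le\tau$, (3) gives $|h(t)-\varepsilon|\lesssim\varepsilon^{1+(p-1)/4}$. For allowed $t>\tau$, (8) gives $|h(t)-h(\tau)|\lesssim\varepsilon^{3/2}+\varepsilon\tau^{-d/2}$. Both errors are $o(\varepsilon)$. ∎

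**Proof of Theorem 1(1).** Since $f\neq0$, a function $\phi$ as in Lemma 7 exists. Lemmas 5–7 give, for every allowed $R$,
$$
\varepsilon^pR^\theta\lesssim M(R)\lesssim1+\varepsilon R^{-b}. \tag{10}
$$
Here $\theta>0$. Also $\theta+b=d+1-dp/2>0$, because $p_S<2+2/d$. Hence every allowed $R$ satisfies
$$
R\lesssim\max\big(\varepsilon^{-p/\theta},\ \varepsilon^{-(p-1)/(\theta+b)}\big).
$$
Since $p(\theta+b)-(p-1)\theta=dp/2-1$, the first term dominates when $p\ge2/d$. Otherwise $d=1$ and $\theta+b=(4-p)/2$. Squaring gives the stated bounds. ∎

## 4. A free wave with values in a half-plane

In Sections 4 and 5 we take $p=p_S$. Then
$$
\gamma=\frac1p,\qquad a=\frac{d-2+\sqrt{d^2+12d+4}}4,\qquad 0<b<\frac d2 .
$$
The condition $d\le9$ is equivalent to $b<4$.

Let $\rho=(t+|x|^2)^{1/2}$. For $r>0$ define
$$
w_r=e^{it\Delta}e^{-|x|^2/4r^2}=\frac{r^d}{(r^2+it)^{d/2}}\exp\Big(-\frac{|x|^2}{4(r^2+it)}\Big).
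$$
With $\ell^2=r^2+t^2/r^2$, we have $\ell\ge r$ and $\ell^2\ge2t$. Therefore
$$
|w_r|=(r/\ell)^{d/2}e^{-|x|^2/4\ell^2}\lesssim\min(1,r/\rho)^{d/2}. \tag{11}
$$
So the integral
$$
W(t,x)=\int_0^\infty r^{-b}w_r(t,x)\,\frac{dr}r
$$
converges absolutely for $t>0$.

**Lemma 8.** If $d\le9$, there are $\omega\in\mathbb C$ with $|\omega|=1$ and $c>0$ such that $\operatorname{Re}(\omega W)\ge c\rho^{-b}$ for all $t>0$ and $x\in\mathbb R^d$.

*Proof.* Put $\alpha=b/2-1$ and $\beta=a/2-1$, so that $\alpha>-1$ and $\beta-\alpha=\gamma\in(0,1)$. Replace $it$ by $\zeta>0$, substitute $\sigma=\zeta/(r^2+\zeta)$, and continue analytically to $\zeta=it$. This gives
$$
W=\tfrac12(it)^{-b/2}\,I\Big(\frac{|x|^2}{4t}\Big),\qquad I(z)=\int_0^1e^{iz\sigma}g(\sigma)\,d\sigma,\qquad g(\sigma)=\sigma^\alpha(1-\sigma)^\beta .
$$
For $z>0$, deform the path to the upward vertical rays from $0$ and $1$:
$$
I(z)=e^{i\pi b/4}\int_0^\infty e^{-zs}s^\alpha(1-is)^\beta ds+I_1(z),\qquad |I_1(z)|\le\int_0^\infty e^{-zs}s^\beta(1+s^2)^{\alpha/2}ds. \tag{12}
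$$
Thus $(1+z)^{b/2}I(z)$ extends continuously to $[0,\infty]$, with value $\Gamma(b/2)e^{i\pi b/4}$ at infinity. It suffices to place this compact curve in an open half-plane whose boundary passes through $0$. Below we write $s=\tan\varphi$.

*Case $d=1,2$.* Here $-1<\alpha<\beta<0$, $b<0.6$ and $b/a<0.42$. We show that $\operatorname{Re}(e^{-i\pi b/4}I)>0$. For $z\le\pi/2$ this holds because $|z\sigma-\pi b/4|<\pi/2$. For $z\ge\pi/2$, use
$$
\operatorname{Re}(1-is)^\beta=(\cos\varphi)^{|\beta|}\cos(\beta\varphi)\ge\cos^2\varphi\ge1-s^2 .
$$
Then (12) gives
$$
z^{b/2}\operatorname{Re}(e^{-i\pi b/4}I)\ge\Gamma(\tfrac b2)\Big(1-\frac{b(b+2)}{4z^2}\Big)-\Gamma(\tfrac a2)z^{-\gamma}\ge\tfrac45\Gamma(\tfrac b2)-\Gamma(\tfrac a2).
$$
The right side is positive: since $0.88\le\Gamma\le1$ on $[1,2]$, we have $\Gamma(a/2)/\Gamma(b/2)\le b/(0.88a)<1/2$.

For $3\le d\le9$ we have $I(0)>0$ and $\sin(\pi b/4)>0$. It is then enough to show that $\operatorname{Im}I(z)>0$ for $z>0$. Indeed, the arguments of the curve then lie in a compact subset of $[0,\pi)$.

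*Case $d=3,4,5$.* Here $\alpha<0\le\beta$, so $g$ is positive and strictly decreasing. Extend $g$ by zero and pair consecutive half-periods of $\sin z\sigma$. This gives $\operatorname{Im}I(z)>0$.

*Case $6\le d\le9$.* Here $0<\alpha<1$, $0<\beta<2$ and $\alpha+\beta\le5/2$. The claim is clear for $z\le\pi$.

For $\pi<z\le2\pi$, put $\sigma_0=\pi/z\ge1/2$. Since $g=[\sigma(1-\sigma)]^\alpha(1-\sigma)^\gamma$, we have $g(\sigma_0-y)>g(\sigma_0+y)$ for $0<y<1-\sigma_0$. Reflection about $\sigma_0$ proves the claim.

For $z\ge2\pi$, (12) gives
$$
\operatorname{Im}I(z)\ge\int_0^\infty e^{-zs}s^\alpha(1+s^2)^{\beta/2}\big[B(\varphi)-\sin^\gamma\varphi\big]ds,\qquad B(\varphi)=\cos\Big(\frac{\pi\alpha}2-\beta\varphi\Big).
$$
The function $B$ is positive and concave on $[0,\pi/2]$. The explicit formula for $a$ gives the following values, with $\alpha$ and $\beta$ rounded.

| $d$ | $\alpha$ | $\beta$ | $B(0)$ exceeds | $B(\pi/4)$ exceeds |
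|---|---|---|---|---|
| 6 | 0.1771 | 0.8229 | 0.96 | 0.93 |
| 7 | 0.4119 | 1.0881 | 0.79 | 0.97 |
| 8 | 0.6492 | 1.3508 | 0.52 | 0.99 |
| 9 | 0.8884 | 1.6116 | 0.174 | 0.99 |

On $[0,\pi/4]$ we bound $\sin^\gamma\varphi\le\varphi^\gamma$ by a tangent line. For $d=6,7,8$, the tangent at $1$ gives $\varphi^\gamma\le0.36+0.64\varphi$. For $d=9$, the tangent at $0.3$ gives $\varphi^\gamma\le0.12+1.01\varphi$. In each case $B$ exceeds the line by more than $1/20$ at both endpoints, hence on the whole interval by concavity.

So the bracket is at least $1/20$ for $s\le1$, and it is at least $-1$ for $s\geq1$. The weight $s^\alpha(1+s^2)^{\beta/2}$ is at least $s$ for $s\le1$, and at most $2s^{5/2}\le2e^{5(s-1)/2}$ for $s\ge1$. Therefore
$$
z^2\operatorname{Im}I(z)\ge\frac{1-(1+z)e^{-z}}{20}-\frac{2z^2e^{-z}}{z-5/2}.
$$
The right side is increasing for $z\ge2\pi$, and at $z=2\pi$ it exceeds $0.049-0.040>0$. ∎

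## 5. Blow-up at the Strauss exponent

**Proposition 9.** Let $p=p_S$, $d\le9$, $\|u_0\|_1\le1$ and $0<\kappa\le1/2$. Suppose that $R_*=e^S$ is allowed and that $M(R)\ge\kappa$ for $1\le R\le R_*$. Then $S\le C(d)\kappa^{1-p}$.

By the lower bound in (10), which also holds for $\theta=0$, we may take $\kappa=c\varepsilon^p$ when $u_0=\varepsilon f$. So the proposition implies Theorem 1(2).

*Proof.* All constants depend only on $d$. Let $\mu_*$ be the restriction of $\mu$ to $\{\rho\le R_*\}$. For $R=e^s$, $s\ge0$, define
$$
Z(s)=R^{-b}\int w_R\,d\mu_*,\qquad A(s)=R^{-b}\int\min(1,R/\rho)^{d/2}\,d\mu_* .
$$
Here $Z(s)$ is the scale-invariant amplitude of the mode generated at frequency $1/R$, and $A(s)$ is the size of the source at scale $R$. The function $A$ is continuous. By (6), $\mu_*(\rho\le R)\lesssim R^b$ for all $R\ge1$. Since $b<d/2$, a dyadic summation gives
$$
A(s)\le C_A\qquad(s\ge0). \tag{13}
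$$

**Step 1: the source generates the low-frequency mode.** We claim that for $0\le s_1<s_2$,
$$
\int_{s_1}^{s_2}A\le C_1\Big(\int_{s_1}^{s_2}|Z|+A(s_1)+A(s_2)\Big). \tag{14}
$$
Let $K(y)=\min(e^{by},e^{-\gamma y})$, so that $A(s)=\int K(\log\rho-s)\,\rho^{-b}d\mu_*$. Fix $(t,x)$ and set
$$
y=\log\rho,\qquad F(s)=\rho^be^{-bs}w_{e^s}(t,x),\qquad E=K(y-s_1)+K(y-s_2).
$$
By (11), $|F(s)|\lesssim K(y-s)$. By Lemma 8, $\operatorname{Re}\big(\omega\int_{\mathbb R}F\big)\ge c$.

If $y\notin[s_1,s_2]$, the integral of $K(y-s)$ over $[s_1,s_2]$ is $O(E)$. If $y\in[s_1,s_2]$, its integral over the complement is $O(E)$. In both cases,
$$
\int_{s_1}^{s_2}K(y-s)\,ds\le C\operatorname{Re}\Big(\omega\int_{s_1}^{s_2}F(s)\,ds\Big)+C'E .
$$
Integrating against $\rho^{-b}d\mu_*$ proves (14).

**Step 2: the mode feeds the source at larger scales.** Let $L\ge1$, $2L\le s\le S-L$ and $R=e^s$.

For $t\le R^2$ we have $\chi_R\lesssim\min(1,R/\rho)^{d/2}$. If in addition $\rho>R_*$, then $|x|\ge R_*/2\ge e^LR/2$. So (5) gives
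$$
\kappa\le M(R)\lesssim A(s)+e^{-L}. \tag{15}
$$

For $0<r\le R$, let $H(r)=r^{-b}\int u(rR,x)\,\overline{w_r(rR,x)}\,dx$. At time $t=rR$ we have $R\le\ell\le\sqrt2R$, so $|w_r|\lesssim(r/R)^{d/2}\chi_R$. We apply Hölder's inequality and the identities $p\gamma=1$ and $dp/2-d=1-b$ to get
$$
|H(r)|^p\lesssim rR^{1-b}\int|u(rR,x)|^p\chi_R\,dx .
$$
Different frequencies thus reach distance $R$ at different times. The substitution $t=rR$ yields
$$
\int_0^R|H(r)|^p\,\frac{dr}r\lesssim M(R). \tag{16}
$$

Next we compare $H$ with $Z$. For $1\le r\le R$, (7) gives
$$
|Z(\log r)|\le|H(r)|+r^{-b}+r^{-b}\int_{t\le rR,\ \rho>R_*}|w_r|\,d\mu+r^{-b}\int_{t>rR}|w_r|\,d\mu_* .
$$
In the first integral, $\ell\le\sqrt2R$ and $|x|\ge R$, so
$$
|w_r|\lesssim(r/\ell)^{d/2}(\ell/|x|)^{d+1}\lesssim(r/R)^{d/2}\chi_R .
$$
In the second, $\ell\ge R$, so (11) gives $|w_r|\lesssim(r/R)^{d/2}\min(1,R/\rho)^{d/2}$. Together the last two terms are at most $C(r/R)^\gamma(M(R)+A(s))\lesssim(r/R)^\gamma$. Hence
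$$
|Z(\log r)|^p\lesssim|H(r)|^p+r^{-bp}+r/R .
$$
Integrate over $e^L\le r\le e^{-L}R$ against $dr/r$, and use (15) and (16):
$$
\kappa+\int_L^{s-L}|Z|^p\lesssim A(s)+e^{-L}+e^{-bpL}.
$$
Now take $L=C_2\log(2/\kappa)$ with $C_2$ large, and absorb the last two terms into $\kappa$. With $c_1>0$ independent of $C_2$, we obtain
$$
A(s)\ge c_1\Big(\kappa+\int_L^{s-L}|Z|^p\Big)\qquad(2L\le s\le S-L). \tag{17}
$$

**Step 3: iteration.** Let $s_0\ge2L$, $n\ge L$, $s_0+5n\le S-L$ and $\lambda\ge c_1\kappa$. We claim that
$$
A\ge\lambda\ \text{ on }[s_0,S-L]\quad\Longrightarrow\quad A\ge c_2n\lambda^p\ \text{ on }[s_0+5n,S-L]. \tag{18}
$$
Let $G(y)=\int_{s_0+2n-y}^{s_0+2n+y}A$. If $G'\ge G/(2C_1)$ throughout $[n,2n]$, then
$$
4nC_A\ge G(2n)\ge e^{n/(2C_1)}G(n)\ge2nc_1\kappa\,e^{L/(2C_1)} .
$$
This is false when $C_2$ is large enough. So $C_1G'(y)<G(y)/2$ for some $y\in[n,2n]$.

Since $G'(y)$ is the sum of the values of $A$ at the two endpoints, (14) gives
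$$
\int_{s_0}^{s_0+4n}|Z|\ge\frac{G(y)}{2C_1}\ge\frac{n\lambda}{C_1}.
$$
By Hölder's inequality, $\int_{s_0}^{s_0+4n}|Z|^p\gtrsim n\lambda^p$. Now (17) proves (18).

By (17), $A\ge c_1\kappa$ on $[2L,S-L]$. Apply (18) successively with
$$
\lambda_j=2^jc_1\kappa,\qquad n_j=L+2\lambda_j^{1-p}/c_2,\qquad j=0,1,\dots
$$
Each application doubles the lower bound. For some $J\lesssim L$ we have $\lambda_J>C_A$. By (13), the interval must be exhausted before $J$ steps are completed. Therefore
$$
S\le3L+5\sum_{j<J}n_j\lesssim L^2+\kappa^{1-p}\lesssim\kappa^{1-p}.\qquad∎
$$

## 6. Proofs of Theorems 3 and 4

### Proof of Theorem 3

We first recall Strauss's argument for $p>p_S$. In this range $\delta(q)<1<p\delta(q)$ and $H^1\subset L^q$. For small data in $H^1\cap L^{q'}$, the dispersive estimate makes the Duhamel map a contraction in the norm $\sup_t\langle t\rangle^{\delta(q)}\|u(t)\|_q$. By (2) and the Strichartz estimates, the fixed point is the $L^2$ solution.

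By Theorem 1, it remains to treat $p=p_S$ and $d\ge10$. Then $p<1.4$, so $p<q'=1+1/p$.

Fix $f=\phi\in C_c^\infty$ with $\|f\|_2=1$, and let $\varepsilon$ be small. If $T^*(\varepsilon f)<\infty$, then $\varepsilon f$ is a datum of the required kind. Otherwise let $U$ be its global solution. By Lemma 7,
$$
\Big|\int U(t)\,\overline{e^{it\Delta}\phi}\,dx\Big|\ge\varepsilon/2\qquad(t\ge0). \tag{19}
$$

Let $N=\lceil C_3\varepsilon^{-p}\rceil$, where $C_3$ will be chosen independently of $\varepsilon$. For $1\le j\le N$ and a large parameter $\Theta$, put
$$
r_j=2^j,\qquad x_j=j\Theta e_1,\qquad U_j(t,x)=r_j^{-a}U\Big(\frac t{r_j^2},\frac{x-x_j}{r_j}\Big),\qquad u_0=\sum_{j=1}^NU_j(0).
$$
For large $\Theta$ the summands of $u_0$ have disjoint supports. Since $d/q'=a$ at $p=p_S$,
$$
\|u_0\|_{H^k}\lesssim\varepsilon\sum_jr_j^{-\gamma}\lesssim\varepsilon,\qquad\|u_0\|_{q'}\lesssim\varepsilon N^{1/q'}\lesssim\varepsilon^{1-p/q'} .
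$$
Both bounds tend to zero with $\varepsilon$. Fix $\varepsilon$, and suppose for contradiction that the solution $u$ is global for all large $\Theta$.

On any fixed interval $[0,T]$, the function $\sum U_j$ is bounded in $L^mL^q$ uniformly in $\Theta$. Moreover,
$$
\Big|\sum U_j\Big|^p-\sum|U_j|^p\to0\quad\text{in }L^{m'}L^{q'}\quad\text{as }\Theta\to\infty .
$$
To see this, approximate $U$ in $L^mL^q$ by functions compactly supported in $x$, and use (2). Applying the Strichartz estimates and (2) on finitely many short intervals then gives
$$
u-\sum U_j\to0\quad\text{in }C([0,T];L^2). \tag{20}
$$

Let $u^j(t,x)=r_j^au(r_j^2t,x_j+r_jx)$ and $h_j(t)=\int u^j(t)\overline{e^{it\Delta}\phi}\,dx$. The norms $\|u^j(0)\|_1$ are bounded independently of $\Theta$. By (8), there is $\tau$ independent of $\Theta$ such that $|h_j(t)-h_j(\tau)|\le\varepsilon/8$ for all $j$ and all $t\ge\tau$.

By (20), $u^j(\tau)\rightharpoonup U(\tau)$ in $L^2$ as $\Theta\to\infty$. In view of (19), we can fix $\Theta$ so that $|h_j(t)|\ge\varepsilon/4$ for all $j$ and all $t\ge\tau$.

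Apply (9) to $u^j$ at radius $R/r_j$ and undo the scaling. For all large $R$,
$$
R^{-b}\int_{r_jR/2}^{r_jR}\!\int\chi_R(x-x_j)\,d\mu\ge c_\phi\varepsilon^p .
$$
These time intervals have disjoint interiors. For large $R$ they lie in $[0,R^2]$, and $\chi_R(x-x_j)\le2\chi_R(x)$. Hence $M(R)\ge c_\phi C_3/2$. But Lemma 5 gives $\limsup_{R\to\infty}M(R)\le C_0$. Choosing $C_3>2C_0/c_\phi$ gives a contradiction. ∎

### Proof of Theorem 4

Suppose that $u$ is global. We first show that
$$
\int_0^\infty\|u(t)\|_2^2\,dt<\infty. \tag{21}
$$
For $d=2$ we have $b=0$, so this follows from (6).

Let $d=3$, so that $p=p_S$, $a=2$ and $b=1$. Rescaling by $\lambda$ replaces $\|u_0\|_1$ by $\lambda^{-1}\|u_0\|_1$ and $M(R)$ by $M(\lambda R)$. We may therefore assume $\|u_0\|_1\le1$.

By (8), the limit $h(\infty)$ exists for each $\phi\in\mathcal S$. If it were nonzero for some $\phi$, then (9) would give $M(R)\ge\kappa>0$ for all large $R$. After a further rescaling, this contradicts Proposition 9. So $h(\infty)=0$ for every $\phi$. Taking Gaussians in (7), we get
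$$
\Big|\int w_r\,d\mu\Big|\le\|u_0\|_1\le1\qquad(r>0). \tag{22}
$$

The proofs of (13) and (14) apply with $\mu_*=\mu$. By (22), $|Z(s)|\le e^{-s}$, so they give $\int_0^\infty A<\infty$.

For $R\ge1$, write $\tilde r=(r^2+R^2)^{1/2}$ and apply the heat semigroup in $x$ to $W$:
$$
\Psi=e^{R^2\Delta}W=\int_0^\infty r^2\,\tilde r^{-3}\,w_{\tilde r}\,\frac{dr}r .
$$
By Lemma 8 and the positivity of the heat kernel, $\operatorname{Re}(\omega\Psi)\ge0$ everywhere, and $\operatorname{Re}(\omega\Psi)\gtrsim R^{-1}$ on $\{\rho\le R\}$. Since $\int|w_{\tilde r}|\,d\mu\lesssim\tilde rA(\log\tilde r)$ and $A$ is bounded and integrable, Fubini's theorem applies. By (22),
$$
R^{-1}\mu(\rho\le R)\lesssim\Big|\int\Psi\,d\mu\Big|\le\int_0^\infty r\,\tilde r^{-3}\,dr=R^{-1}.
$$
Letting $R\to\infty$ proves (21).

Now let $u_0\ne0$. By uniqueness, $y=\|u(t_0)\|_2>0$ for every $t_0$. By (3), $\|u(t)\|_2\ge y/2$ on $[t_0,t_0+cy^{-2/\gamma}]$. In both dimensions $\gamma\le1$, so whenever $y\le1$,
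$$
\int_{t_0}^\infty\|u(t)\|_2^2\,dt\gtrsim y^{2-2/\gamma}\ge1 .
$$
By (21), there are arbitrarily large $t_0$ with $y\le1$, while the left side tends to zero. This is a contradiction. ∎

## 7. Proof of Theorem 2

Constants may depend on $f$. By (4), the free wave $u_L=\varepsilon e^{it\Delta}f$ satisfies
$$
\|u_L(t)\|_r\lesssim\varepsilon\langle t\rangle^{-\delta(r)}\qquad(1\le r\le\infty). \tag{23}
$$

### 7.1. The range $1+2/d\le p<p_S$

Define $Q\in(2,\infty)$ by $\delta(Q)=1/p$. Then $(2p,Q)$ is admissible, and $Q>q$ because $p<p_S$. For $0\le\sigma<1/p$, define $r_\sigma\in(Q',2]$ by $1/r_\sigma=1/2+\sigma/d$.

The norm of $e^{it\Delta}g$ in $L^p([\tau,2\tau];L^Q)$ is at most $C\tau^{1/(2p)}\|g\|_2$ by the Strichartz estimate, and at most $C\|g\|_{Q'}$ by the dispersive estimate. Interpolation, in the spirit of [K], bounds it by $C\tau^{(1/p-\sigma)/2}\|g\|_{r_\sigma}$. Summing over dyadic $\tau$ and using Minkowski's inequality gives
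$$
\|DG\|_{L^p([0,T];L^Q)}\lesssim T^{(1/p-\sigma)/2}\|G\|_{L^1([0,T];L^{r_\sigma})}. \tag{24}
$$

Set
$$
\sigma_0=\frac{d(p-1)}2-1\ge0,\qquad \nu=\frac12\Big(\frac1p-\sigma_0\Big)=\frac{(p-1)\theta}{2p}>0 .
$$
Then $r_{\sigma_0}=Q/p$. By (23),
$$
\big\||u_L(t)|^p\big\|_{r_\sigma}\lesssim\varepsilon^p\langle t\rangle^{-1+\sigma-\sigma_0}. \tag{25}
$$

Let $T=c\,\varepsilon^{-2p/\theta}$ and $T'<\min(T,T_\varepsilon)$. Put $v=u-u_L=-iD|u|^p$ and $y=\|v\|_{L^p([0,T'];L^Q)}$, which is finite by the local theory. All sources below are restricted to $[0,T']$. We claim that, for small $\varepsilon$,
$$
y\lesssim T^\nu(\varepsilon^p+y^p). \tag{26}
$$
Fix a small $\eta>0$.

*Case $p>1+2/d$.* Split $|u|^p=G_1+G_2$ with $|G_1|\lesssim|u_L|^p$ and $|G_2|\lesssim|v|^p$. By (24) with $\sigma=\sigma_0$, the term $G_2$ contributes $O(T^\nu y^p)$.

For $G_1$, use (24) and (25) with $\sigma=\sigma_0+\eta$ on $\{t\le\sqrt T\}$, and with $\sigma=\sigma_0-\eta$ on $\{t>\sqrt T\}$. Each part contributes $O(T^{\nu\mp\eta/2}\varepsilon^pT^{\pm\eta/2})=O(T^\nu\varepsilon^p)$.

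*Case $p=1+2/d$.* Now $\sigma_0=0$, $Q=2p$ and $\nu=1/(2p)$. Write $|u|^p=|u_L|^p+G$ with $|G|\lesssim|u_L|^{p-1}|v|+|v|^p$. We have
$$
\|v\|_{L^\infty L^2}\le\big\||u|^p\big\|_{L^1L^2}\lesssim\varepsilon^p\log T+y^p .
$$
Since $\varepsilon^{p-1}(\log T)^2\le1$ for small $\varepsilon$,
$$
\|G\|_{L^1L^2}\lesssim\varepsilon^{p-1}(\log T)\|v\|_{L^\infty L^2}+y^p\lesssim\varepsilon^p+y^p .
$$
So (24) handles $G$. The part of $|u_L|^p$ with $t\le\sqrt T$ is treated as before.

For times $s>\sqrt T$ we use the pointwise bound
$$
\big|\nabla|u_L(s)|\big|\le\frac{|(x+2is\nabla)u_L(s)|}{2s}=\frac{\varepsilon|e^{is\Delta}(xf)|}{2s}.
$$
Together with (23), it gives $\|\nabla|u_L(s)|^p\|_2\lesssim\varepsilon^ps^{-2}$, while $\||u_L(s)|^p\|_2\lesssim\varepsilon^ps^{-1}$. By the Gagliardo–Nirenberg inequality,
$$
\big\|e^{i(t-s)\Delta}|u_L(s)|^p\big\|_Q\lesssim\varepsilon^ps^{-1-1/p}.
$$
This part therefore contributes $O(T^{1/p}\varepsilon^pT^{-1/(2p)})=O(T^\nu\varepsilon^p)$. This proves (26).

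Since $T^\nu\varepsilon^{p-1}=c^\nu$, continuity in $T'$ gives $y\le\varepsilon$ if $c$ is small.

Suppose that $T_\varepsilon\le T$. Then $u\in L^p([0,T_\varepsilon);L^Q)$. Define $r$ by $1-2/r=(p-1)/Q$, and put $n=2/\delta(r)$. Since $Q>q$, we have $2<r<q$ and $\delta(r)<1/p$. Thus $(n,r)$ is admissible, and Hölder's inequality gives
$$
\big\||u|^p\big\|_{L^{n'}(I;L^{r'})}\le C_T\|u\|_{L^p(I;L^Q)}^{p-1}\|u\|_{L^n(I;L^r)}
$$
for compact intervals $I\subset[0,T_\varepsilon)$. The first norm on the right is uniformly small for $I$ near $T_\varepsilon$. The Strichartz estimates then bound $\|u(t)\|_2$ as $t\uparrow T_\varepsilon$, a contradiction. Hence $T_\varepsilon>T$.

### 7.2. The case $p=p_S$

Now $\delta(q)=1/p$. To obtain the sharp exponent we keep track of each scale separately, using rearrangements.

Let $g^*$ be the decreasing rearrangement of $|g|$, and let $g^{**}(V)=V^{-1}\int_0^Vg^*$. We use the following standard facts [BS]: the map $g\mapsto g^{**}(V)$ is a norm, and
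$$
g^*(V)\le g^{**}(V)\le V^{-1/r}\|g\|_r,\qquad (g_1g_2)^*(2V)\le g_1^*(V)\,g_2^*(V).
$$

Fix $\eta>0$ so small that $1/r_\pm=1/q\pm\eta\in(0,1/2)$ and $1/p+d\eta<1$. Note that $\delta(r_\pm)=1/p\mp d\eta$. Put $\Lambda(z)=\min(z^\eta,z^{-\eta})$. For $G\in L^{q'}$ and $\tau>0$ we have the Calderón-type estimate
$$
V^{1/q}(e^{i\tau\Delta}G)^{**}(V)\lesssim\tau^{-1/p}\int_0^\infty\Lambda\Big(\frac{VV'}{\tau^d}\Big)V'^{\,1/q'}G^*(V')\,\frac{dV'}{V'}. \tag{27}
$$
To prove it, let $G_j$ be the restriction of $G$ to $\{G^*(2^{j+1})<|G|\le G^*(2^j)\}$, a set of measure at most $2^{j+1}$. The dispersive estimate with $r=r_\pm$ gives
$$
V^{1/q}(e^{i\tau\Delta}G_j)^{**}(V)\lesssim\tau^{-1/p}(2^jV/\tau^d)^{\mp\eta}\,2^{j/q'}G^*(2^j).
$$
Choosing the better sign and summing over $j\in\mathbb Z$ gives (27).

Translate the initial time to $t=1$, and redefine $u_L$ and $D$ accordingly. For $u\in C([1,T];L^q)$ set
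$$
E_u(\lambda)=\sup_{1\le t\le T}t^{1/p}(\lambda t^d)^{1/q}\,u(t)^{**}(\lambda t^d),\qquad \|u\|_X=\|E_u\|_{L^p(d\lambda/\lambda)} .
$$
The Lorentz embedding $L^{q,p}\subset L^q$ gives $\sup_t\|u(t)\|_q\lesssim\|u\|_X$. With Fatou's lemma, this shows that the functions of finite norm form a Banach space $X$. By (23) with $r=r_\pm$, we have $E_{u_L}\lesssim\varepsilon\Lambda$. So $\|u_L\|_X\lesssim\varepsilon$, uniformly in $T$.

Let $u,v\in X$ and $G=|u|^p-|v|^p$. Then $G\in C([1,T];L^{q'})$, so $DG\in C([1,T];L^q)$ by the dispersive estimate. Put
$$
F=(E_u+E_v)^{p-1}E_{u-v},\qquad P(\lambda)=\int_0^\infty\Lambda(\lambda\lambda')F(\lambda')\,\frac{d\lambda'}{\lambda'} .
$$
Fubini's theorem and Hölder's inequality give
$$
\|P\|_{L^1(d\lambda/\lambda)}\lesssim\big(\|u\|_X+\|v\|_X\big)^{p-1}\|u-v\|_X .
$$
Since $1/q'=p/q$, at $V'=2\lambda's^d$ we have
$$
V'^{\,1/q'}G(s)^*(V')\lesssim s^{-1}F(\lambda').
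$$
Apply (27) with $\tau=t-s$ and $V=\lambda t^d$, and use $\Lambda(\zeta z)\le\zeta^\eta\Lambda(z)$ for $\zeta\ge1$. This gives
$$
t^{1/p}V^{1/q}(DG(t))^{**}(V)\lesssim\int_1^t\Big(\frac t{t-s}\Big)^{1/p+d\eta}P(\lambda s^d)\,\frac{ds}s .
$$
The singularity at $s=t$ is integrable, and $P(\lambda s^d)\asymp P(\lambda t^d)$ for $t/2\le s\le t$. Hence
$$
E_{DG}(\lambda)\lesssim\int_{1/2}^TP(\lambda s^d)\,\frac{ds}s .
$$
As a function of $\lambda$, the right side has supremum $O(\|P\|_{L^1})$ and $L^1(d\lambda/\lambda)$ norm $\log(2T)\|P\|_{L^1}$. Consequently
$$
\big\|D(|u|^p-|v|^p)\big\|_X\lesssim(\log2T)^{1/p}\big(\|u\|_X+\|v\|_X\big)^{p-1}\|u-v\|_X .
$$
So $u\mapsto u_L-iD|u|^p$ is a contraction on a ball of radius $C\varepsilon$ in $X$ whenever $\log2T\le c\,\varepsilon^{-p(p-1)}$. Its fixed point lies in $L^\infty L^q$. By (2), the Strichartz estimates and uniqueness, it is the $L^2$ solution. Thus $T_\varepsilon\ge T-1$, which completes the proof. ∎
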